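# A sharp inverse theorem for correlations without Abelian embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a $k$-ary distribution with no Abelian embedding. Bhangale, Khot, Liu and Minzer proved that bounded functions with $k$-wise correlation $\varepsilon$ under $\mu^{\otimes n}$ satisfy $\mathrm{Stab}_{1-\delta}(f_i)\ge\delta$, where $1/\delta$ is a tower of $k^{O(k)}$ exponentials in $1/\varepsilon$. We prove the optimal bound $\mathrm{Stab}_{1-c}(f_i)\ge\varepsilon^2$, with $c>0$ independent of $\varepsilon$. The main new tool is a polynomial inverse theorem for the swap norm. It also gives polynomial bounds in the local and global inverse theorems for all pairwise-connected 3-ary distributions.

## 1. Introduction

Throughout, $\mu$ is a distribution on a product $\Sigma_1\times\dots\times\Sigma_k$ of finite sets. Its marginals $\mu_i$ have full support, and each atom has probability at least $\alpha$, where $0<\alpha\le1/2$. For $f_i:\Sigma_i^n\to\mathbb C$ put
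$$\Lambda(f_1,\dots,f_k)=\Lambda_\mu(f_1,\dots,f_k)=\mathbb E_{(x_1,\dots,x_k)\sim\mu^{\otimes n}}\prod_{i=1}^k f_i(x_i).$$
An *Abelian embedding* of $\mu$ consists of an Abelian group $G$ and maps $\sigma_i:\Sigma_i\to G$, not all constant, with $\sum_i\sigma_i(x_i)=0$ on $\operatorname{supp}\mu$. We write $f^{=d}$ for the degree-$d$ Efron–Stein component of $f$ with respect to the relevant marginal, and
$$\mathrm{Stab}_\rho(f)=\sum_d\rho^d\|f^{=d}\|_2^2\qquad(\rho\ge0).$$

### Previous results

Suppose that $\mu$ has no Abelian embedding, the $f_i$ are 1-bounded, and $|\Lambda(f_1,\dots,f_k)|\ge\varepsilon$. Bhangale, Khot and Minzer [2] conjectured that $\mathrm{Stab}_{1-\delta}(f_i)\ge\delta$ for some $\delta>0$ independent of $n$. The known bounds, as recorded in [5], are as follows.

| Case | Bound on $\delta$ | Source |
|---|---|---|
| connected support | $\varepsilon^{O(1)}$ | Mossel [10] |
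| $k=3$ | $\exp(-\varepsilon^{-O_\alpha(1)})$ | Bhangale–Khot–Minzer [3] |
| all $k$ | $\exp(-\exp(\cdots\exp(\varepsilon^{-O_\alpha(1)})))$, with $k^{O(k)}$ exponentials | Bhangale–Khot–Liu–Minzer [5, Theorem 1] |

To my knowledge the general bound has not been improved. It is still the bound used in the October 2026 paper [6]. See [9] for a survey.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that the following holds with $c=\exp(-C\,k!/\alpha)$. If $\mu$ has no Abelian embedding, then for all $n$ and all $f_i:\Sigma_i^n\to\mathbb C$,*
$$|\Lambda(f_1,\dots,f_k)|^2\le \mathrm{Stab}_{1-c}(f_1)\prod_{i=2}^k\|f_i\|_\infty^2. \tag{1}$$

By symmetry, any index can play the role of $1$. So 1-bounded functions with $|\Lambda|\ge\varepsilon$ satisfy
$$\mathrm{Stab}_{1-c}(f_i)\ge\varepsilon^2\quad\text{for all }i,$$
and [5, Theorem 1] holds with $\delta=\min(c,\varepsilon^2)$.

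Also $\mathrm{Stab}_{1-c}(f_i)\le\|f_i^{\le d}\|_2^2+e^{-cd}$. Hence there is a function $L$ with
$$\|L\|_2=1,\qquad \deg L\le\lceil c^{-1}\log(2/\varepsilon^2)\rceil,\qquad|\langle f_i,L\rangle|\ge\varepsilon/\sqrt2 .$$

These bounds are optimal in the following senses.

**Proposition 2.**

(a) *No $\delta>\varepsilon^2$ is possible. So the best $\delta$ in [5, Theorem 1] is exactly $\varepsilon^2$ whenever $\varepsilon^2\le c$.*

(b) *Degree $\Omega_\mu(\log(1/\varepsilon))$ is necessary for $f_1$, unless $x_1$ is independent of $(x_2,\dots,x_k)$ under $\mu$.*

(c) *For each fixed $k\ge3$, the largest $c=c(k,\alpha)$ for which (1) always holds is $\exp(-\Theta_k(1/\alpha))$ as $\alpha\to0$.*

I do not claim that the dependence on $k$ is optimal.

The method also applies to some distributions that have Abelian embeddings. A *phase product* is a function $Q(y)=\xi\prod_jQ_j(y_j)$ with $|\xi|=1$ and $|Q_j|\equiv1$. Let $\mathrm{pc}(f)=\max_Q|\langle f,Q\rangle|$, the maximum being over phase products.

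Write $S\sim p$ if $S\subseteq[n]$ contains each element independently with probability $p$. For a function $f$ on $(\Sigma^n,\pi^{\otimes n})$, let $f_{S,z}$ be the function on $\Sigma^S$ obtained by fixing the coordinates outside $S$ to $z$. The symbol $\mathbb E_p$ denotes the average over $S\sim p$ and $z\sim\pi^{\otimes S^c}$.

**Theorem 3.** *Let $k\ge2$. Suppose that the marginal $\mu_{-k}$ on the first $k-1$ coordinates has no Abelian embedding, and that the bipartite graph $\operatorname{supp}\mu_{1,k}$ is connected. There are $\gamma,C'>0$, depending only on $k$ and $\alpha$, such that all 1-bounded functions with $|\Lambda(f_1,\dots,f_k)|\ge\varepsilon$ satisfy:*

(a) $\mathbb E_\gamma\,\mathrm{pc}((f_1)_{S,z})\ge\varepsilon^8$;

(b) *$\mathrm{Stab}_{1-\gamma/2}(f_1\overline Q)\ge\varepsilon^{C'}$ for some phase product $Q$ on $\Sigma_1^n$.*

For $\varepsilon\le1/2$, part (b) gives $|\langle f_1,LQ\rangle|\ge\varepsilon^{O(1)}$ with $\|L\|_2=1$ and $\deg L=O(\log(1/\varepsilon))$.

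The hypothesis holds for every pairwise-connected 3-ary distribution. In that case the previous local bound was $\exp(-\varepsilon^{-O_\alpha(1)})$ [4]. For general $k$ it was a tower [5, Lemma 1.4]. Part (b) is a polynomial form of the global inverse theorems of [4, 5].

**Corollary 4.** *Let $k,|\Sigma|\ge2$. Let $\mu$ on $\Sigma^k$ have no Abelian embedding, have all marginals equal to $\pi$, and have every $(a,\dots,a)$ in its support. Let $n\ge2$ and $A\subseteq\Sigma^n$. If every tuple in $A^k\cap\operatorname{supp}\mu^{\otimes n}$ has $x_1=\dots=x_k$, then $\pi^{\otimes n}(A)=O_\mu((\log n)^{-1/(2k)})$.*

Burgin, Fragkos, Kruzel, Lacey and Stokolosa [6] verify these hypotheses for their restricted polynomial progressions in $\mathbb F_p^n$. Corollary 4 replaces the $k^{O(k)}$-fold iterated logarithm in their density bound by a single logarithm.

### Method and credit

The outer induction on $k$ follows [5]. It applies Cauchy–Schwarz, replaces the functions one at a time by product functions, and treats product functions by a lattice argument. The swap norm was introduced in this setting in [4].

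Two steps are new.

- Theorem 5 is a polynomial inverse theorem for the swap norm, at a constant restriction rate. It removes every exponential loss.
- Lemma 10 upgrades any polynomial bound at a constant noise rate to the sharp inequality (1).

The proof of Theorem 1 is self-contained. Its induction starts at $k=1$ and uses none of the inverse theorems above.

## 2. Basic facts

Inner products are linear in the first argument. For $\rho\in[0,1]$, the noise operator $T_\rho$ resamples each coordinate with probability $1-\rho$. It is a contraction on $L^\infty$ and multiplies $f^{=d}$ by $\rho^d$, so $\mathrm{Stab}_\rho(f)=\langle T_\rho f,f\rangle$. This description gives
$$\mathbb E_p\,\mathrm{Stab}_{1-t}(f_{S,z})=\mathrm{Stab}_{1-pt}(f)\qquad(0\le t\le1). \tag{2}$$
A random restriction of rate $p$ followed by one of rate $q$ is a random restriction of rate $pq$.

For all $\rho\geq 0$, $\mathrm{Stab}_\rho$ is nondecreasing in $\rho$, invariant under complex conjugation, and multiplicative under tensor products. By Cauchy–Schwarz, for $\rho>0$,
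$$|\langle f,h\rangle|^2\le\mathrm{Stab}_\rho(f)\,\mathrm{Stab}_{1/\rho}(h). \tag{3}$$

If $\mu$ has no Abelian embedding, then neither does any marginal, since an embedding of a marginal extends by zero maps. Moreover, each bipartite graph $\operatorname{supp}\mu_{i,j}$ is connected. Otherwise a component $X$ would give the embedding $\sigma_i=1_X$, $\sigma_j=-1_X$ into $\mathbb Z$.

## 3. A polynomial inverse theorem for the swap norm

Let $H_1,\dots,H_n$ be finite-dimensional complex Hilbert spaces. Put $H_S=\bigotimes_{j\in S}H_j$, with $H_\emptyset=\mathbb C$, and $H=H_{[n]}$. Let $W_T$ be the operator on $H\otimes H$ that exchanges the two copies of $H_j$ for each $j\in T$. Define the orthogonal projections
$$\Pi_S=\prod_{j\in S}\frac{I+W_{\{j\}}}2=\mathbb E_{T\subseteq S}W_T,\qquad \Pi=\Pi_{[n]},$$
where $T$ is a uniform subset of $S$. The fourth power of the swap norm is
$$\mathrm{sw}(\psi)=\|\Pi(\psi\otimes\psi)\|^2 .$$

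For $u\in H_S$ define $\psi[u]\in H_{S^c}$ by $\langle\psi[u],v\rangle=\langle\psi,u\otimes v\rangle$. Put
$$\omega_S(\psi)=\max\Big\{\|\psi[P]\|^2:\ P=\bigotimes_{j\in S}P_j,\ \|P_j\|=1\Big\}.$$

**Theorem 5.** *If $\|\psi\|\le1$, then $\mathbb E_{S\sim1/4}\,\omega_S(\psi)\ge\mathrm{sw}(\psi)^2$.*

For a unit vector, $\mathrm{sw}(\psi)$ is the acceptance probability of the Harrow–Montanaro product test [7]. The analyses in [7, 12, 1] compare it with the overlap of $\psi$ with a product vector on *all* factors. No dimension-free lower bound on that overlap is possible when $\mathrm{sw}(\psi)\le1/2$, which is the range we need. Induction through the Schmidt decomposition at one factor, used below, also appears in Soleimanifar and Wright [12].

### Two identities

Let $g_j$ be independent standard complex Gaussian vectors in $H_j$, and write $\hat a=\langle a,g_1\otimes\dots\otimes g_n\rangle$ for $a\in H$. Wick's formula gives $\mathbb E\,(g_j\otimes g_j)(g_j\otimes g_j)^*=I+W_{\{j\}}$. Therefore
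$$\langle\Pi(a\otimes b),a'\otimes b'\rangle=2^{-n}\,\mathbb E\big[\hat a\,\hat b\,\overline{\hat a'\,\hat b'}\big]. \tag{4}$$
In particular $\mathrm{sw}(a)=2^{-n}\mathbb E|\hat a|^4$, and Hölder's inequality gives
$$|\langle\Pi(a\otimes a),b\otimes a\rangle|^4\le\mathrm{sw}(a)^3\,\mathrm{sw}(b). \tag{5}$$

Now write $\phi=\sum_{i=1}^m u_i\otimes v_i$, where $u_1,\dots,u_m$ is an orthonormal basis of $H_1$. Let $\theta_i$ be independent and uniform on the unit circle, and put $v_\theta=\sum_i\theta_iv_i$. Integrating over $g_1$ gives
$$\mathrm{sw}(\phi)=2^{-(n-1)}\,\mathbb E\Big(\sum_i|\hat v_i|^2\Big)^2.$$
For complex numbers $t_i$ we have $\mathbb E_\theta|\sum\theta_it_i|^4=2(\sum|t_i|^2)^2-\sum|t_i|^4$. Hence
$$\mathrm{sw}(\phi)=\frac12\,\mathbb E_\theta\,\mathrm{sw}(v_\theta)+\frac12\sum_i\mathrm{sw}(v_i). \tag{6}$$

### Product vectors that depend on the other factors

Define
$$V_S(\phi)=\max\sum_{e\in\mathcal B}|\langle\phi,P_e\otimes e\rangle|^2 .$$
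The maximum is over orthonormal bases $\mathcal B$ of $H_{S^c}$ and unit product vectors $P_e\in H_S$, one for each $e\in\mathcal B$. Let $V(\phi)=\mathbb E_{S\sim1/2}V_S(\phi)$. Note that $V_S(t\phi)=|t|^2V_S(\phi)$.

**Lemma 6.** $\mathrm{sw}(\phi)\le\|\phi\|^2V(\phi)$.

*Proof.* We induct on $n$. For $n=0$ both sides equal $|\phi|^4$.

Let $n\ge1$ and, by homogeneity, $\|\phi\|=1$. By the singular value decomposition we can choose the basis $(u_i)$ so that the $v_i$ are pairwise orthogonal. Some of them may be zero. Then $\sum\|v_i\|^2=1$, and $\|v_\theta\|=1$ for every $\theta$. Below, $S$ is a uniform subset of $\{2,\dots,n\}$.

Using product vectors of the form $u_i\otimes P_e$ shows that $V_{S\cup\{1\}}(\phi)\ge V_S(v_i)$ for each $i$. By induction,
$$\mathbb E_SV_{S\cup\{1\}}(\phi)\ge\max_iV(v_i)\ge\sum_i\|v_i\|^2V(v_i)\ge\sum_i\mathrm{sw}(v_i).$$

For every orthonormal basis $(b_\ell)$ of $H_1$ we have $V_S(\phi)\ge\sum_\ell V_S(\phi[b_\ell])$. To see this, let $\mathcal B_\ell$ be optimal for $\phi[b_\ell]$ and use the basis $\bigcup_\ell\{b_\ell\otimes e:e\in\mathcal B_\ell\}$. Take
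$$b_\ell=m^{-1/2}\sum_i\overline{\theta_i\zeta^{i\ell}}\,u_i\qquad(\ell=1,\dots,m),$$
where $\zeta$ is a primitive $m$-th root of unity. Each $\phi[b_\ell]$ is distributed as $m^{-1/2}v_\theta$. Averaging over $\theta$ and using induction,
$$\mathbb E_SV_S(\phi)\ge\mathbb E_\theta V(v_\theta)\ge\mathbb E_\theta\,\mathrm{sw}(v_\theta).$$

Average the two lower bounds and apply (6). ∎

### Proof of Theorem 5

Put $\Psi=\Pi(\psi\otimes\psi)$, $r=\|\Psi\|^2=\mathrm{sw}(\psi)$ and $\Omega=\mathbb E_{T\sim1/4}\,\omega_T(\psi)$. We may assume $r>0$. We will apply Lemma 6 to the vector $\phi\in H$ defined by
$$\langle\phi,b\rangle=\langle\Psi,b\otimes\psi\rangle\qquad(b\in H).$$
Since $\langle\phi,\psi\rangle=r$, we have $\|\phi\|\ge r$.

We claim that $V(\phi)\le r\Omega$. For $u,u'\in H_T$ and $v,v'\in H_{T^c}$, expanding $\psi$ across $H_T\otimes H_{T^c}$ gives
$$\big\langle W_T((u\otimes v)\otimes\psi),\,(u'\otimes v')\otimes\psi\big\rangle=\langle v,v'\rangle\,\langle\psi[u'],\psi[u]\rangle. \tag{7}$$
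Fix $S$, $\mathcal B$ and $(P_e)$ as in the definition of $V_S$, and set $Y_e=\Pi_S((P_e\otimes e)\otimes\psi)$. To compute $\langle Y_e,Y_{e'}\rangle$, average (7) over $T\subseteq S$, splitting $P_e$ and $P_{e'}$ into their factors on $T$ and on $S\setminus T$. The factor $\langle v,v'\rangle$ is a multiple of $\langle e,e'\rangle$. So the $Y_e$ are pairwise orthogonal, and
$$\|Y_e\|^2\le\mathbb E_{T\subseteq S}\,\omega_T(\psi).$$
Since $\Pi_S\Psi=\Psi$, we have $\langle\phi,P_e\otimes e\rangle=\langle\Psi,Y_e\rangle$. Bessel's inequality now gives
$$V_S(\phi)\le r\,\mathbb E_{T\subseteq S}\,\omega_T(\psi).$$
Averaging over $S\sim1/2$ proves the claim.

By (5), Lemma 6 and the claim,
$$\|\phi\|^8=|\langle\Psi,\phi\otimes\psi\rangle|^4\le r^3\,\mathrm{sw}(\phi)\le r^4\|\phi\|^2\,\Omega .$$
Thus $\Omega\ge\|\phi\|^6/r^4\ge r^2$. ∎

### Passing to phase products

From now on $H_j=L^2(\Sigma,\pi)$.

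**Lemma 7.** *If $|f|\le1$ and $P$ is a product function with $\|P\|_2=1$, then $|\langle f,P\rangle|^2\le\mathrm{pc}(f)$.*

*Proof.* By continuity we may assume that $P$ has no zeros. The function
$$F(s)=\mathbb E\big[\,\overline f\cdot(P/|P|)\cdot|P|^{2s}\big]$$
is entire, and it is bounded on the strip $0\le\operatorname{Re}s\le1$. On $\operatorname{Re}s=0$, the function $(P/|P|)|P|^{2s}$ is a phase product, so $|F|\le\mathrm{pc}(f)$. On $\operatorname{Re}s=1$ we have $|F|\le\mathbb E|P|^2=1$. The three-lines theorem gives $|F(1/2)|^2\le\mathrm{pc}(f)$. ∎

We have $\omega_S(f)=\max_P\mathbb E_z|\langle f_{S,z},P\rangle|^2$. So Theorem 5 and Lemma 7 give, for 1-bounded $f$,
$$\mathbb E_{1/4}\,\mathrm{pc}(f_{S,z})\ge\mathrm{sw}(f)^2. \tag{8}$$

## 4. From correlation to the swap norm

Given $\gamma\in(0,1/4]$ and $s\in[0,1]$, define
$$B_s(f)=\mathbb E_{J\sim4\gamma}\,\mathbb E_{z,z'}\,\|\Pi(f_{J,z}\otimes f_{J,z'})\|^2 .$$
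Here $\Pi$ acts on $H_J\otimes H_J$, $z\sim\pi^{\otimes J^c}$, and $z'$ is obtained from $z$ by resampling each coordinate with probability $s$. In particular $B_0(f)=\mathbb E_{4\gamma}\,\mathrm{sw}(f_{J,z})$.

**Proposition 8.** *Let $k\ge2$, and let the graph $\operatorname{supp}\mu_{1,k}$ be connected. Suppose that $c_0\in(0,1]$ and*
$$|\Lambda_{\mu_{-k}}(g_1,\dots,g_{k-1})|^2\le\mathrm{Stab}_{1-c_0}(g_1)$$
*for all 1-bounded $g_i$ on any number of coordinates. Put $\gamma=c_0\alpha^3/4$. Then for all 1-bounded $f_1,\dots,f_k$:*

(a) *$|\Lambda(f_1,\dots,f_k)|^4\le B_s(f_1)$ for $0\le s\le\alpha^3/4$;*

(b) $|\Lambda(f_1,\dots,f_k)|^8\le\mathbb E_\gamma\,\mathrm{pc}((f_1)_{S,z})$.

*Proof.* Part (b) follows from (a) with $s=0$, Jensen's inequality and (8). To prove (a), write $f=f_1$, $\pi=\mu_1$, $\beta=\alpha^3/2$ and $p=\beta c_0=2\gamma$. Note that $p\le1/16$.

*Step 1: Cauchy–Schwarz.* Sample $x\sim\mu$, and then sample $x'\sim\mu$ conditioned on $x'_k=x_k$. Let $\mu'$ be the law of $(x,x')$, and let $\Delta$ be the law of $(x,x)$. Since $\mu'(x,x)\ge\alpha\mu(x)$, we can write $\mu'=\beta\Delta+(1-\beta)\nu$ for a distribution $\nu$.

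Cauchy–Schwarz in $x_k$ gives
$$|\Lambda|^2\le\mathbb E_{\mu'^{\otimes n}}\prod_{i<k}f_i(x_i)\overline{f_i(x_i')}=\mathbb E_{J\sim\beta}\,\mathbb E_{(w,w')\sim\nu^{\otimes J^c}}\,\Lambda_{\mu_{-k}}(g_1,\dots,g_{k-1}),$$
where $g_i=(f_i)_{J,w_i}\overline{(f_i)_{J,w_i'}}$. By Jensen's inequality and the hypothesis, $|\Lambda|^4\le\mathbb E\,\mathrm{Stab}_{1-c_0}(g_1)$.

By (2) with $t=1$, we have $\mathrm{Stab}_{1-c_0}(g)=\mathbb E_{c_0}|\mathbb E\,g_{S,y}|^2$. Composing the two restrictions gives
$$|\Lambda|^4\le\mathbb E_{S\sim p}\,\mathbb E_{(z,z')\sim\kappa^{\otimes S^c}}|\langle f_{S,z},f_{S,z'}\rangle|^2. \tag{9}$$
Here $\kappa$ is the distribution on $\Sigma_1^2$ determined by
$$\operatorname{law}(x_1,x_1')=p\operatorname{law}(x_1,x_1)+(1-p)\kappa.$$
It is symmetric, and both its marginals are $\pi$.

*Step 2: a spectral gap.* Let $K_0$ and $K$ be the self-adjoint Markov operators on $L^2(\pi)$ associated with $\operatorname{law}(x_1,x_1')$ and $\kappa$. Then $K_0=pI+(1-p)K$. The operator $K_0$ is positive semidefinite, because $\langle K_0h,h\rangle=\mathbb E|\mathbb E[h(x_1)\mid x_k]|^2$.

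Join $a,b\in\Sigma_1$ if they have a common neighbour in $\operatorname{supp}\mu_{1,k}$. This graph is connected and has at most $1/\alpha$ vertices. Each edge $ab$ satisfies $\Pr[x_1=a,x_1'=b]\ge\alpha^2$. For $h$ of mean zero, Cauchy–Schwarz along a path gives
$$\langle(I-K_0)h,h\rangle=\tfrac12\mathbb E|h(x_1)-h(x_1')|^2\ge\alpha^3\max_{a,b}|h(a)-h(b)|^2\ge\alpha^3\|h\|_2^2 .$$
So the eigenvalues of $K$ on mean-zero functions lie in $[-p/(1-p),\,1-\alpha^3]$. In particular their absolute values are at most $1-\alpha^3$. Comparing eigenvalues in a tensor eigenbasis, we get $K^{\otimes S^c}\preceq T_{1-q}$ for every $q\in[0,\alpha^3]$.

*Step 3: comparison.* For $y,y'\in\Sigma_1^S$ put $G_{y,y'}(z)=f(y,z)\overline{f(y',z)}$. With $y,y'\sim\pi^{\otimes S}$ independent,
$$|\langle f_{S,z},f_{S,z'}\rangle|^2=\mathbb E_{y,y'}\,G_{y,y'}(z)\overline{G_{y,y'}(z')}.$$
So (9) and Step 2 give, for every $q\in[0,\alpha^3]$,
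$$|\Lambda|^4\le\mathbb E_{S\sim p}\,\mathbb E_{z,z'}|\langle f_{S,z},f_{S,z'}\rangle|^2, \tag{10}$$
where now $z'$ is obtained from $z$ by resampling each coordinate with probability $q$.

For functions $a,b$ on $\Sigma_1^J$, expanding $\Pi=\mathbb E_{S\subseteq J}W_S$ gives
$$\|\Pi(a\otimes b)\|^2=\mathbb E_{S\subseteq J}\,\mathbb E_{w,w'}|\langle a_{S,w},b_{S,w'}\rangle|^2,$$
with $w,w'$ independent. Substitute this into $B_s(f)$. Each coordinate then lies in $S$ with probability $p$. It lies outside $S$ and is resampled with probability $p+(1-2p)s$. Hence $B_s(f)$ equals the right side of (10) with
$$q=\frac{p+(1-2p)s}{1-p}\le\frac{16}{15}\Big(\frac{\alpha^3}2+\frac{\alpha^3}4\Big)\le\alpha^3.$$
This proves (a). ∎

## 5. Proof of Theorem 1

### Phase products

The following is a quantitative version of the lattice argument in [5, Lemma 3.3].

**Lemma 9.** *Let $k\ge2$, suppose that $\mu$ has no Abelian embedding, and put $\tau=\alpha^5k^{-1/\alpha}/16$. For every $f$ and all phase products $Q_2,\dots,Q_k$,*
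$$|\Lambda(f,Q_2,\dots,Q_k)|^2\le\mathrm{Stab}_{1-\tau}(f).$$

*Proof.* Consider the free Abelian group with generators $e_{i,a}$, for $i\in[k]$ and $a\in\Sigma_i$. For each atom $x$ put $v_x=\sum_ie_{i,x_i}$. In the quotient by the $v_x$, the maps $a\mapsto e_{i,a}$ sum to zero on $\operatorname{supp}\mu$, so they are constant. Thus for $a,b\in\Sigma_1$ there are integers $m_x$ with
$$e_{1,a}-e_{1,b}=\sum_xm_xv_x. \tag{11}$$

We can arrange that $\sum|m_x|\le M:=\alpha^{-2}k^{1/(2\alpha)}$. Let $N\le1/\alpha$ be the number of atoms. Choose a maximal linearly independent family $\mathcal F$ among the $v_x$, and a nonzero maximal minor $D$ of the matrix with columns $\mathcal F$. By Hadamard's inequality, all minors of this size formed from the $v_x$ and $e_{1,a}-e_{1,b}$ have absolute value at most $k^{N/2}$. By Cramer's rule, each $Dv_x$ is an integer combination of $\mathcal F$. So we may take $0\le m_x<|D|$ for $v_x\notin\mathcal F$. Cramer's rule then bounds the remaining coefficients by $Nk^{N/2}$. Hence $\sum|m_x|\le N^2k^{N/2}\le M$.

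Put $U=\prod_{i\ge2}Q_i(x_i)$ and $h=\mathbb E[U\mid x_1]$. By (3), it suffices to show that $\mathrm{Stab}_{1/(1-\tau)}(h)\le1$. The function $h$ is a tensor product of one-variable functions of the same form. So we may assume $n=1$.

Let $\eta\ge0$ be defined by
$$\alpha\eta^2=1-\|h\|_2^2=\mathbb E|U-h(x_1)|^2.$$
Then $|U(x)-h(x_1)|\le\eta$ on every atom. Write $h=|h|u$ with $|u|\equiv1$. Since $|U|=1$, we have $|u-h|=1-|h|\le\eta$. Hence $|\overline{u(x_1)}U(x)-1|\le2\eta$ on every atom.

Apply to (11) the homomorphism to the unit circle given by $e_{1,t}\mapsto\overline{u(t)}$ and $e_{i,t}\mapsto Q_i(t)$ for $i\ge2$. It yields $|u(a)-u(b)|\le2M\eta$, and so $|h(a)-h(b)|\le4M\eta$. Therefore $\operatorname{Var}h\le8M^2\eta^2$. Since $\tau=\alpha/(16M^2)\le 1/2$,
$$\mathrm{Stab}_{1/(1-\tau)}(h)=\|h\|_2^2+\frac{\tau}{1-\tau}\operatorname{Var}h\le1-\alpha\eta^2+16\tau M^2\eta^2=1.\qquad∎$$

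### Improving the exponent

**Lemma 10.** *Let $A\ge1$ and $b\in(0,1]$. Suppose that*
$$|\Lambda(f_1,\dots,f_k)|^{2A}\le\mathrm{Stab}_{1-b}(f_1)$$
*for all $n$ and all 1-bounded $f_i$. Then (1) holds with $c=\frac12\,12^{-A}b$.*

*Proof.* Put $\lambda=12^{-A}b$. Let $f_2,\dots,f_k$ be 1-bounded, and put $h=\mathbb E[\prod_{i\ge2}f_i(x_i)\mid x_1]$. Then $|h|\le1$. For an integer $m\ge1$, consider the 1-bounded function
$$g=2^{-m}\big(I-T_{e^{-\lambda/m}}\big)^mh .$$
Since $1-e^{-1}\ge1/2$,
$$\Lambda(\overline g,f_2,\dots,f_k)=\langle h,g\rangle=2^{-m}\sum_d(1-e^{-\lambda d/m})^m\|h^{=d}\|_2^2\ge4^{-m}\sum_{d\ge m/\lambda}\|h^{=d}\|_2^2 .$$
Since $1-e^{-t}\le t$,
$$\mathrm{Stab}_{1-b}(\overline g)\le\sup_{t\ge0}\,e^{-bt}\Big(\frac{\lambda t}{2m}\Big)^{2m}=\Big(\frac\lambda{eb}\Big)^{2m}\le12^{-2Am}.$$
The hypothesis gives $\langle h,g\rangle\le12^{-m}$. Therefore
$$\sum_{d\ge m/\lambda}\|h^{=d}\|_2^2\le3^{-m}.$$
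This also holds for $m=0$. Grouping the degrees into the intervals $[m/\lambda,(m+1)/\lambda)$, we obtain
$$\mathrm{Stab}_{e^\lambda}(h)\le\sum_{m\ge0}e^{m+1}3^{-m}=:C_0<\infty .$$

This bound holds for every $n$. Apply it to the tensor powers $f_i^{\otimes N}$, for which $h$ becomes $h^{\otimes N}$. We get $\mathrm{Stab}_{e^\lambda}(h)^N\le C_0$ for all $N$, so $\mathrm{Stab}_{e^\lambda}(h)\le1$.

Finally, (3) and $e^{-\lambda}\le1-\lambda/2$ give
$$|\Lambda(f_1,\dots,f_k)|^2=|\langle f_1,\overline h\rangle|^2\le\mathrm{Stab}_{1-\lambda/2}(f_1)$$
for every $f_1$. Rescaling $f_2,\dots,f_k$ gives (1). ∎

### The induction

We construct $c_k=c_k(\alpha)$ such that (1) holds with $c=c_k$ for all $k$-ary $\mu$ with no Abelian embedding. For $k=1$ take $c_1=1$, since $|\mathbb Ef|^2=\mathrm{Stab}_0(f)$.

Let $k\ge2$ and $\gamma=c_{k-1}\alpha^3/4$. By Section 2 and the induction hypothesis, Proposition 8 applies with $c_0=c_{k-1}$, for every ordering of the $k$ indices.

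Let $f_1,\dots,f_k$ be 1-bounded and fix $i$. Put $h=\mathbb E[\prod_{l\ne i}f_l(x_l)\mid x_i]$. Then $|h|\le1$ and
$$|\Lambda(f_1,\dots,f_k)|^2\le\|h\|_2^2=\Lambda(f_1,\dots,\overline h,\dots,f_k),$$
with $\overline h$ in position $i$. Apply Proposition 8(b) at position $i$ to the last expression. With $S\sim\gamma$ and $z=(z_1,\dots,z_k)\sim\mu^{\otimes S^c}$, it gives
$$\mathbb E_{S,z}\max_Q\big|\mathbb E[h_{S,z_i}Q]\big|\ge|\Lambda(f_1,\dots,f_k)|^{16},$$
where $Q$ ranges over phase products.

For each $Q$, the number $\mathbb E[h_{S,z_i}Q]$ is the conditional expectation, given $S$ and $z_i$, of $\Lambda((f_1)_{S,z_1},\dots,Q,\dots,(f_k)_{S,z_k})$. By the triangle inequality,
$$\mathbb E_{S,z}\max_Q\big|\Lambda((f_1)_{S,z_1},\dots,Q,\dots,(f_k)_{S,z_k})\big|\ge|\Lambda(f_1,\dots,f_k)|^{16}. \tag{12}$$

A restriction of a phase product is a phase product. So we may apply (12) for $i=k,k-1,\dots,2$ in turn, each time to the maximizing tuple from the previous step. With Jensen's inequality at each step, and $A=16^{k-1}$, this gives
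$$\mathbb E_{\gamma^{k-1}}\max_{Q_2,\dots,Q_k}|\Lambda((f_1)_{S,z},Q_2,\dots,Q_k)|\ge|\Lambda(f_1,\dots,f_k)|^{A}.$$
Square this inequality, and use Jensen's inequality, Lemma 9 and (2):
$$|\Lambda(f_1,\dots,f_k)|^{2A}\le\mathbb E_{\gamma^{k-1}}\mathrm{Stab}_{1-\tau}((f_1)_{S,z})=\mathrm{Stab}_{1-\tau\gamma^{k-1}}(f_1).$$
Lemma 10 now proves (1) with
$$c_k=\tfrac12\,12^{-16^{k-1}}\cdot\frac{\alpha^5k^{-1/\alpha}}{16}\cdot\Big(\frac{c_{k-1}\alpha^3}4\Big)^{k-1}.$$

Put $\ell_k=\log(1/c_k)$. Then $\ell_1=0$ and $\ell_k\le(k-1)\ell_{k-1}+O(16^k/\alpha)$, with an absolute implied constant. Dividing by $(k-1)!$ and summing,
$$\frac{\ell_k}{(k-1)!}\le O(1/\alpha)\sum_{j\ge2}\frac{16^j}{(j-1)!}=O(1/\alpha).$$
So $c_k\ge\exp(-C\,k!/\alpha)$. This proves Theorem 1. ∎

Theorem 3(a) now follows from Proposition 8(b) and Theorem 1 applied to $\mu_{-k}$, with $\gamma=c_{k-1}\alpha^3/4$.

## 6. Optimality: proof of Proposition 2

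(a) Take $f_1\equiv\varepsilon$ and $f_i\equiv1$ for $i\ge2$. Then $\Lambda=\varepsilon$, and $\mathrm{Stab}_\rho(f_1)=\varepsilon^2$ for all $\rho$.

(b) Suppose $x_1$ is not independent of $(x_2,\dots,x_k)$. Then for some $a_1,\dots,a_k$, the functions $g_1=1_{a_1}-\mu_1(a_1)$ and $g_i=1_{a_i}$ for $i\ge2$ have correlation $t\ne0$. Their $m$-th tensor powers have correlation $t^m$. But $g_1^{\otimes m}$ is orthogonal to every function of degree less than $m$.

(c) The lower bound on $c$ is Theorem 1. For the upper bound it suffices to treat $k=3$, since we can add one-letter alphabets. Let $\mu$ be uniform on the following $3m+1$ triples in $\{0,\dots,m\}^3$:
$$(0,0,0),\qquad(1,0,0),\qquad(j,0,j),\ (0,j,j)\quad(1\le j\le m),\qquad(j,j,j+1)\quad(1\le j<m).$$
Thus $\alpha=1/(3m+1)$.

Suppose that $\sum_i\sigma_i(x_i)=0$ on these triples. After shifting by constants, $\sigma_i(0)=0$ for all $i$. The triples then force
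$$\sigma_1=\sigma_2=-\sigma_3,\qquad\sigma_1(1)=0,\qquad\sigma_1(j+1)=2\sigma_1(j)\quad(1\le j<m).$$
So all the $\sigma_i$ vanish, and $\mu$ has no Abelian embedding.

Let $\zeta$ be a primitive $2^m$-th root of unity closest to $1$. Put $g(0)=1$ and $g(j)=\zeta^{2^{j-1}}$ for $j\ge1$. The product $g(x_1)g(x_2)\overline{g(x_3)}$ equals $\zeta$ at $(1,0,0)$ and equals $1$ at every other atom. Hence, with $n=1$,
$$|\Lambda(g,g,\overline g)|^2\ge1-\alpha|1-\zeta|^2.$$
Since $g(m)=-1$, we have $\operatorname{Var}g\ge4\mu_1(0)\mu_1(m)\ge\alpha$. So $\mathrm{Stab}_{1-c}(g)\le1-c\alpha$. Inequality (1) therefore forces $c\le|1-\zeta|^2=O(4^{-m})$. ∎

## 7. The global theorem: proof of Theorem 3(b)

Write $f=f_1$, $\pi=\mu_1$, $\gamma=c_{k-1}\alpha^3/4$ and $s=\alpha^3/4$. By Proposition 8(a), $B_s(f)\ge\varepsilon^4$. Implied constants in this section depend only on $k$ and $\alpha$.

### Step 1: phase products that do not depend on $z$

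We use the general hypercontractivity theorem [11, Chapter 10]. It states that if all atoms of $\pi$ have mass at least $\alpha$, $r>2$, and $0\le\rho\le(r-1)^{-1/2}\alpha^{1/2-1/r}$, then $\|T_\rho F\|_2\le\|F\|_{r/(r-1)}$ for all real functions $F$ on the product space.

Take $\rho=\sqrt{1-s}$ and $r$ sufficiently close to $2$, and put $\theta=1-2/r$. Interpolating between $L^1$ and $L^2$ gives, for $F\ge0$,
$$\mathrm{Stab}_{1-s}(F)\le\|F\|_1^{2\theta}\|F\|_2^{2-2\theta}=\mathrm{Stab}_0(F)^\theta\,\mathrm{Stab}_1(F)^{1-\theta}.$$
By (4), for every $t\in[0,1]$,
$$B_t(f)=\mathbb E_J\,2^{-|J|}\,\mathbb E_g\,\mathrm{Stab}_{1-t}(F_{J,g}),\qquad\text{where } F_{J,g}(z)=|\widehat{f_{J,z}}|^2\ge0 .$$
Hölder's inequality gives $B_s\le B_1^\theta B_0^{1-\theta}\le B_1^\theta$. Thus
$$\mathbb E_{J\sim4\gamma}\|\Pi_J(f\otimes f)\|^2=B_1(f)\ge\varepsilon^{4/\theta}.$$

Fix $J$ and regard $H_{J^c}$ as a single extra tensor factor. We have $W_{J^c}(f\otimes f)=W_J(f\otimes f)$ and $\Pi_JW_J=\Pi_J$. So for this factorization, $\mathrm{sw}(f)=\|\Pi_J(f\otimes f)\|^2$. Apply Theorem 5, and note that deleting the extra factor from $S$ can only increase $\omega_S$. Averaging over $J$ gives
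$$\mathbb E_{S\sim\gamma}\,\omega_S(f)\ge\varepsilon^{8/\theta}.$$

Write $\omega_S(f)=|\langle f,P\otimes v\rangle|^2$, with $P$ a unit product vector and $v\in H_{S^c}$ a unit vector. The function $f[v]$ is 1-bounded. By Lemma 7 there is a phase product $Q^S=\prod_{j\in S}Q^S_j$ with
$$a_S:=\|f[Q^S]\|_2\ge|\langle f[v],Q^S\rangle|\ge\omega_S(f).$$
Hence $a_S\le1$ and $\mathbb E_{S\sim\gamma}\,a_S^2\ge e^{-\ell}$, where $\ell=(16/\theta)\log(1/\varepsilon)$.

### Step 2: the local products agree

This step is an entropy version of a standard argument in direct product testing; compare [8]. Let $\mathbf P$ be the law of $S\sim\gamma$. We use the variational inequality
$$\mathbb E_\nu X\le\mathrm{KL}(\nu\|\nu_0)+\log\mathbb E_{\nu_0}e^X. \tag{13}$$

For unit vectors put $D(u,v)=1-|\langle u,v\rangle|^2=\frac12\|uu^*-vv^*\|_{\mathrm{HS}}^2$. Then $0\le D\le1$ and $D(u,w)\le2D(u,v)+2D(v,w)$. Let $D_j(S,T)=D(Q_j^S,Q_j^T)$ for $j\in S\cap T$, and $D_j(S,T)=0$ otherwise. Put $D(S,T)=\sum_jD_j(S,T)$.

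The functions $f^S=Q^S\otimes f[Q^S]$ satisfy $\langle f^S,f\rangle=a_S^2$, so $\|\mathbb E_Sf^S\|_2\ge e^{-\ell}$. They also satisfy
$$|\langle f^S,f^T\rangle|\le a_Sa_T\prod_{j\in S\cap T}|\langle Q^S_j,Q^T_j\rangle|\le a_Sa_Te^{-D(S,T)/2}.$$
Therefore $Z:=\mathbb E_{\mathbf P^2}\,a_Sa_Te^{-D(S,T)/2}\ge e^{-2\ell}$.

Let $\mathbf R$ be the law of $(S,T)$ with density $a_Sa_Te^{-D(S,T)/2}/Z$ relative to $\mathbf P^2$. Then
$$\mathrm{KL}(\mathbf R\|\mathbf P^2)+2\,\mathbb E_{\mathbf R}\log(1/a_S)+\tfrac12\mathbb E_{\mathbf R}D(S,T)=\log(1/Z)\le2\ell .$$
All three terms are nonnegative, so each is $O(\ell)$.

Sample $T$ from its marginal under $\mathbf R$. Then sample $S,S'$ independently from the conditional law given $T$. By the chain rule, this triple has divergence at most $4\ell$ from $\mathbf P^3$. The variable $Y=\sum_{j\in T}D_j(S,S')$ is at most $2D(S,T)+2D(S',T)$, so $\mathbb EY=O(\ell)$.

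For fixed $S,S'$, the inequality $1-e^{-t}\ge t/2$ on $[0,1]$ gives
$$\mathbb E_{T\sim\mathbf P}\,e^{-Y}=\prod_j\big(1-\gamma(1-e^{-D_j(S,S')})\big)\le e^{-\gamma D(S,S')/2}.$$
So (13) with $X=\gamma D(S,S')/2-Y$ and $\nu_0=\mathbf P^3$ shows that $\mathbb E\,D(S,S')=O(\ell)$ for our triple.

By averaging and the chain rule, we can fix $T$ so that the conditional law $\nu$ of $S$ satisfies
$$\mathrm{KL}(\nu\|\mathbf P)+\mathbb E_\nu\log(1/a_S)+\mathbb E_{\nu\times\nu}D(S,S')=O(\ell). \tag{14}$$

### Step 3: one global product

Divergence from a product measure is at least the sum of the divergences of the marginals. So, by (14) and Pinsker's inequality, only $O(\ell)$ indices $j$ have $\nu(j\in S)<\gamma/2$. For these indices put $Q_j\equiv1$.

For every other $j$, averaging over $S'\sim\nu$ conditioned on $j\in S'$ gives a choice $Q_j=Q_j^{S'}$ with
$$\mathbb E_\nu\big[1_{j\in S}\,D(Q_j^S,Q_j)\big]\le(2/\gamma)\,\mathbb E_{\nu\times\nu}D_j .$$
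Put $Q=\prod_jQ_j$ and $X_S=\sum_{j\in S}D(Q_j^S,Q_j)$. Then $\mathbb E_\nu X_S=O(\ell)$.

The function $R_S=\prod_{j\in S}Q_j^S\overline{Q_j}$ satisfies
$$\mathrm{Stab}_2(R_S)=\prod_{j\in S}\big(1+D(Q_j^S,Q_j)\big)\le e^{X_S}.$$
By (3),
$$a_S^2=\mathbb E_z|\langle(f\overline Q)_{S,z},R_S\rangle|^2\le e^{X_S}\,\mathbb E_z\,\mathrm{Stab}_{1/2}((f\overline Q)_{S,z}).$$
Finally, (2), (13) and (14) give
$$\mathrm{Stab}_{1-\gamma/2}(f\overline Q)\ge\mathbb E_{\mathbf P}\,a_S^2e^{-X_S}\ge\exp\big(\mathbb E_\nu[2\log a_S-X_S]-\mathrm{KL}(\nu\|\mathbf P)\big)\ge e^{-O(\ell)}.$$
The right side is $\varepsilon^{O(1)}$. ∎

## 8. Proof of Corollary 4

Let $f=1_A$ and $\delta=\mathbb Ef>0$. Let $c$ be as in Theorem 1. For any $g$ with values in $[0,1]$, replace the $k$ copies of $g$ by $\mathbb Eg$ one at a time. Applying (1) to each error term gives
$$\Lambda_\mu(g,\dots,g)\ge(\mathbb Eg)^k-k\big(\mathrm{Stab}_{1-c}(g)-\mathrm{Stab}_0(g)\big)^{1/2}.$$

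Let $\mu^{(t)}$ sample from $\mu$ with probability $t$, and otherwise output $(a,\dots,a)$ with $a\sim\pi$. Apply the last inequality to $g=f_{S,z}$ and average over restrictions of rate $t$. By Jensen's inequality and (2),
$$\Lambda_{\mu^{(t)}}(f,\dots,f)\ge\delta^k-k\big(\mathrm{Stab}_{1-ct}(f)-\mathrm{Stab}_{1-t}(f)\big)^{1/2}.$$

Put $m=\lceil4k^2\delta^{-2k}\rceil$. For $t=1,c,\dots,c^{m-1}$, the differences in parentheses telescope, and their sum is at most $1$. So for one of these $t$, the left side is at least $\delta^k/2$.

By hypothesis only constant tuples contribute to the left side. Since $\operatorname{supp}\mu_{1,2}$ is connected, $\mu$ has a non-constant atom. So constant tuples have total probability at most $(1-t\alpha)^n$. It follows that $n\le\alpha^{-1}c^{-m}\log(2/\delta^k)$, and hence $\log n=O_\mu(\delta^{-2k})$. ∎
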